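\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\mathsf d}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Anti-classification for Axiom A diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

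\begin{document}
\maketitle

\begin{abstract}
We show that on every closed manifold of dimension at least 5, topological conjugacy of Axiom A diffeomorphisms is a complete orbit equivalence relation. Starting from dimension 3, it is not Borel and is strictly more complicated than isomorphism of countable graphs. Both results hold already for $C^\infty$ Axiom A diffeomorphisms that have no cycles and are Kupka--Smale. This answers a question of Foreman in dimensions at least 5, and a question of Gorodetski in dimensions at least 3.
\end{abstract}

\section{Introduction}

Hyperbolic systems are the part of smooth dynamics where classification has been most successful. A diffeomorphism satisfies Smale's \emph{Axiom A} \cite{Sm} if its nonwandering set is hyperbolic and periodic points are dense in this set. If, in addition, all stable and unstable manifolds are transverse, then the diffeomorphism is structurally stable \cite{Robb,Robi}, so such diffeomorphisms form only countably many conjugacy classes. Without transversality there are continuous invariants, such as the modulus of Palis \cite{Pal}. This does not by itself rule out a classification.

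Descriptive set theory makes it possible to prove that a classification does not exist. M.~Foreman and A.~Gorodetski \cite{FG} showed that topological conjugacy on the space of all diffeomorphisms has no complete numerical invariant in dimensions at least 2, and is not Borel in dimensions at least 5. They also announced the latter result for all dimensions. B.~Peng \cite{Peng} proved that in dimensions at least 2 this relation is not classifiable by countable structures. N.~Goncharuk \cite{Gon} ruled out complete numerical invariants for analytic flows on the two-torus.

The highest complexity that a conjugacy problem can have is that of a \emph{complete orbit equivalence relation} (see Sec.~\ref{sec-prelim}). J.~Zielinski \cite{Ziel} proved that homeomorphism of compact metric spaces has this complexity. Recently X.~Dai, W.~Deng, Y.~Shi, T.~Wu and Y.~Yang \cite{DDSWY} proved the same for conjugacy of minimal systems on compact metric spaces.

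These results do not address hyperbolic systems. The problem list \cite{open} contains the following two questions. Foreman (Question 1.4) asks for the complexity of topological conjugacy of Axiom A systems. Gorodetski (Question 1.2) asks whether \emph{Kupka--Smale} diffeomorphisms can be classified, and whether their conjugacy relation is Borel. Here Kupka--Smale means that all periodic points are hyperbolic and their invariant manifolds are transverse.

Throughout, $M$ is a closed connected smooth manifold of dimension $d$, and $r\in\{1,2,\dots,\infty\}$. Let $\cA^r(M)\subset\Diff^r(M)$ be the set of diffeomorphisms that satisfy Axiom A, have no cycles, and are Kupka--Smale.

\begin{definition}
Diffeomorphisms $f,f'$ of $M$ are \emph{topologically conjugate}, $f\sim f'$, if $h\circ f=f'\circ h$ for some homeomorphism $h$ of $M$.
\end{definition}

We prove two theorems.

\begin{theorem}\label{th-complete}
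If $d\ge5$, then topological conjugacy on $\cA^r(M)$ is a complete orbit equivalence relation. The same holds on the set of all Axiom A diffeomorphisms, and on the set of all Kupka--Smale diffeomorphisms, in $\Diff^r(M)$.
\end{theorem}

\begin{theorem}\label{th-three}
If $d\ge3$, then isomorphism of countable graphs is Borel reducible to topological conjugacy on $\cA^r(M)$, and there is no Borel reduction in the opposite direction. In particular, topological conjugacy on $\cA^r(M)$ is not Borel.
\end{theorem}

The use of marks left by invariant manifolds is suggested by \cite{Gon}. There the recurrent dynamics is a fixed rotation, and the information is stored in the marks that separatrices leave on a transversal. An equivalence can slide a mark by finitely many steps, but the accumulation of the marks restricts what it can do on the transversal. In our examples the recurrent dynamics is a fixed pair of horseshoes. The marks are holes in regions where a stable and an unstable leaf coincide. A conjugacy can move finitely many marks at will, but it must respect their limit distributions.

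\begin{remark}
The reason for using distributions is the following. In our examples a conjugacy preserves the number of marks in each finite group, and there are only finitely many groups of each size. So the marks cannot be permuted freely, as the usual codings of countable structures require. We use the flexibility of measure-preserving homeomorphisms \cite{OU,OP} instead. The combination of a measure-preserving extension with Hall's marriage theorem, which we use in Lemma \ref{lem-double}, appears in \cite{DDSWY}. To pass from the Hilbert cube to a manifold, we prove a version of the Oxtoby--Ulam theorem for a family of measures (Proposition \ref{prop-OU}).
\end{remark}

\begin{remark}
All our examples on a given manifold can be taken equal outside one wandering box. The complexity comes entirely from tangencies between non-periodic leaves.
\end{remark}

Our methods leave two questions open.

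\emph{Is topological conjugacy of Axiom A diffeomorphisms of surfaces Borel?}

\emph{Does Theorem \ref{th-complete} hold in dimensions 3 and 4?}

\section{Preliminaries: Borel reduction and markings}\label{sec-prelim}

An equivalence relation $E$ on $X$ is \emph{Borel reducible} to an equivalence relation $E'$ on $X'$ if there is a Borel map $F\colon X\to X'$ such that $x\,E\,y$ if and only if $F(x)\,E'\,F(y)$. A relation is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable graphs. We call $E$ a \emph{complete orbit equivalence relation} if it is Borel reducible to the orbit relation of a Borel action of a Polish group on a standard Borel space, and every such orbit relation is Borel reducible to $E$.

The inclusion $\Diff^r(M)\to\Homeo(M)$ reduces $\sim$ to the conjugation action of the Polish group $\Homeo(M)$. So only the lower bound in Theorem \ref{th-complete} needs a proof, and it suffices to prove the lower bounds in both theorems for $\cA^\infty(M)$.

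Let $I=[0,1]$, $\bbN=\{1,2,\dots\}$ and $Q=I^{\bbN}$. We use three known facts.
\begin{itemize}
\item[(F1)] Homeomorphism of nonempty compact subsets of $Q$ is a complete orbit equivalence relation \cite{Ziel}.
\item[(F2)] Isomorphism of linear orders on $\bbN$ is Borel bireducible with isomorphism of countable graphs, and is not Borel \cite{FS}.
\item[(F3)] The relation $x_t-x'_t\to0$ on sequences $x,x'\in I^{\bbN}$ is not classifiable by countable structures \cite{Hj,Kan}.
\end{itemize}

For probability measures on a compact metric space, let
$$\dd(\alpha,\beta)=\sup\Big\{\int F\,d\alpha-\int F\,d\beta \;:\; F \text{ is 1-Lipschitz}\Big\}.$$
This metric induces the weak topology. The \emph{empirical measure} of $x_1,\dots,x_t$ is $\frac1t\sum\delta_{x_j}$.

\begin{lemma}\label{lem-match}
Let $X$ be a compact connected metric space. Let $\alpha$ be a probability measure that gives mass at least $m>0$ to every open ball of radius $\eps/4$.
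\begin{itemize}
\item[(i)] If $\dd(\alpha,\beta)\le m\eps/4$, then $\alpha$ and $\beta$ have a coupling supported on pairs at distance at most $\eps$.
\item[(ii)] If the empirical measures of $x_1,\dots,x_t$ and of $x'_1,\dots,x'_t$ are both within $m\eps/4$ of $\alpha$, then there is a permutation $\pi$ with $\dist(x_j,x'_{\pi(j)})\le2\eps$ for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
By Strassen's theorem \cite{Str}, (i) follows if $\beta(E)\le\alpha(E^\eps)$ for every nonempty closed $E$, where $E^\eps$ is the closed $\eps$-neighborhood of $E$. We may assume $E^\eps\ne X$. By connectedness, some point is at distance exactly $\eps/2$ from $E$. The open ball of radius $\eps/4$ about this point lies in $E^\eps$, and the function $F=\max(0,1-4\dist(\cdot,E)/\eps)$ vanishes on it. Hence
$$\beta(E)\le\int F\,d\beta\le\int F\,d\alpha+m\le\alpha(E^\eps).$$
For (ii), compose the two couplings given by (i) and apply Hall's marriage theorem.
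\end{proof}

Let $\Delta=I^2$. Let $\cH$ be the Polish group of homeomorphisms of $\Delta$ that fix $\partial\Delta$ pointwise; we extend them to $\bbR^2$ by the identity. We write $\|\cdot\|$ for the uniform norm. For $t\in\bbN$, consider the grid $\Gamma_t=(0,1)^2\cap(t+1)^{-2}\bbZ^2$. To \emph{round} a list of $t$ points of $\Delta$ means to replace them, one after another, by the nearest unused points of $\Gamma_t$, with ties broken in a fixed order. This is a Borel operation, and it moves each point by at most $1/t$.

We fix a sequence $m_t$ of one of two kinds: either $m_t=1$ for all $t$, or $m_t=t$ for all $t$.

\begin{definition}
A \emph{marking} is a collection $P=(P_{t,j})$, $t\in\bbN$, $1\le j\le m_t$, where $P_{t,j}$ is a $t$-element subset of $\Gamma_t$.

For an infinite set $S\subset\bbN$, let $\cL(P,S)$ be the set of all limit points of the empirical measures of $P_{t,j}$ as $t\to\infty$ in $S$, with $j$ arbitrary. The marking is \emph{regular} if $\cL(P,\bbN)$ contains no Dirac measure and the supports of any two of its elements intersect.

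Markings $P,P'$ are \emph{asymptotic} if there are $H\in\cH$, permutations $\pi_t$ of $\{1,\dots,m_t\}$, and bijections $b_{t,j}\colon P_{t,j}\to P'_{t,\pi_t(j)}$ such that
$$\max_j\max_{p\in P_{t,j}}|b_{t,j}(p)-H(p)|\to0\quad\text{as }t\to\infty.$$
\end{definition}

The space of markings is a product of finite sets, and we give it the product topology. The dynamical part of the paper is the following statement.

\begin{theorem}\label{th-family}
Suppose that $d\ge3$ and $m_t=1$, or that $d\ge5$ and $m_t=t$. There are an embedding $\Delta\subset M$ and a continuous map $P\mapsto f_P$ from markings to $\cA^\infty(M)$ with the following properties.
\begin{itemize}
\item[(a)] If $P,P'$ are regular and $f_P\sim f_{P'}$, then there is a homeomorphism $h$ of $M$ such that $h_*\cL(P,S)=\cL(P',S)$ for all infinite $S\subset\bbN$.
\item[(b)] If $P,P'$ are asymptotic, then $f_P\sim f_{P'}$.
\end{itemize}
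\end{theorem}

Sections \ref{sec-constr}--\ref{sec-b} contain its proof. Theorems \ref{th-three} and \ref{th-complete} are deduced from it in Sections \ref{sec-three} and \ref{sec-five}.

\section{Construction of the family $f_P$}\label{sec-constr}

Put $n=d-1$, $J=[-5,5]$ and $B=J^n\times[-1,1]$. Points of $B$ are written $(w,z)$, where $w=(u,v)\in\bbR^2\times\bbR^{n-2}$. The sets $J^n\times\{z\}$ are called \emph{slices}. We identify $\Delta$ with $\Delta\times\{0\}\times\{0\}\subset B$.

\begin{lemma}\label{lem-model}
There are a Cantor set $C\subset(-1,1)$, with $C\times C$ of Hausdorff dimension less than $1$, and points $z_0=0$ and $z_1>z_2>\dots\to0$ of $C$, with the following property. For every increasing $C^\infty$ diffeomorphism $\eta$ of $[-1,1]$, there are $f_0\in\Diff^\infty(M)$ and a smooth embedding $B\subset M$ such that:
\begin{enumerate}
\item The sets $f_0^k(B)$, $k\in\bbZ$, are disjoint. For every diffeomorphism $\psi$ supported in the interior of $B$, the map $\psi\circ f_0$ satisfies Axiom A and has no cycles. Its nonwandering set consists of finitely many fixed points and two horseshoes $\Lambda_-,\Lambda_+$, and no orbit goes from $\Lambda_+$ to $\Lambda_-$. Each of $W^u(\Lambda_-)$, $W^s(\Lambda_+)$ is locally the product of an $n$-disc and a Cantor set.
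\item The diameter of $f_0^k(J^n\times\{z\})$ tends to $0$ as $k\to\pm\infty$, uniformly in $z$.
\item For $f_0$, we have $W^s(\Lambda_+)\cap B=J^n\times C$, and the rest of $B$ lies in the basin of a sink. Similarly, $W^u(\Lambda_-)\cap B=J^n\times\eta(C)$, and the rest of $B$ lies in the basin of a source. The slices at heights $\eta(z_t)$, $t\ge0$, do not lie in unstable manifolds of periodic points.
\item Outside $\bigcup_kf_0^k(B)$, invariant manifolds of periodic points of $f_0$ are transverse, and no leaf of $W^u(\Lambda_-)$ has the same 2-jet as a leaf of $W^s(\Lambda_+)$ at any point.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{The horseshoe block.}
Take Smale's horseshoe map on a square with two caps. On two horizontal strips it is affine, with linear part $\pm\operatorname{diag}(1/5,5)$. The rest of the square is mapped into the caps. Both caps are mapped into the lower cap, where the map is a contraction. Multiply this map by a linear contraction of a $(d-2)$-ball and round the corners. We get an orientation-preserving embedding $g$ of a closed $d$-ball into its interior. Its chain recurrent set consists of a sink and a horseshoe $\Lambda$.

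Over the square, $W^s(\Lambda)$ is a union of horizontal $n$-discs. Their heights form a self-similar Cantor set of dimension $\log2/\log5<1/2$. Any horizontal disc stays horizontal and is contracted until it is mapped over the caps; one step later it is in the region where $g$ is a contraction. Thus the diameters of its iterates decay exponentially, uniformly in its height.

Choose a small box between the two legs of the horseshoe, disjoint from the image of $g$. Identify it affinely with $B$ so that slices are horizontal. It meets $W^s(\Lambda)$ in $J^n\times C$, and we can arrange that $\pm1\notin C$. Only countably many slices lie in stable manifolds of periodic points, and only countably many points of $C$ are isolated from the right. So we can center the box and choose $z_t\in C$ so that the slices at heights $z_t$, $t\ge0$, lie in no such manifold.

\textbf{Inserting two blocks.}
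Start with the time-one map of a Morse--Smale gradient flow on $M$ with one sink and one source. Take a small attracting ball $A$ around the sink and a small repelling ball $R$ around the source. By the disc theorem \cite[Ch.~8]{Hi}, we can compose the map with diffeomorphisms supported inside $A$ and $R$ so that the resulting map $f$ is a copy of $g$ on $A$, and $f^{-1}$ is a copy of $g$ on $R$. Denote the horseshoes by $\Lambda_+\subset A$ and $\Lambda_-\subset R$.

We get two boxes $B_+$ and $B_-$, lying in the connected open shells $\operatorname{int}A\setminus f(A)$ and $\operatorname{int}R\setminus f^{-1}(R)$. Some orbit goes from the second shell to the first one, say in $m$ steps. Using the disc theorem again, choose diffeomorphisms $\theta_+,\theta_-$ supported in the respective shells so that for $f_1=\theta_+f\theta_-$, the map $f_1^m$ takes $B_-$ to $B_+$ by the formula $(w,z)\mapsto(w,\eta(z))$. If the orientations disagree, we first reflect one of the $w$-coordinates in $B_-$. Put $B=B_+$.

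The maps $f_1|_A$ and $f_1^{-1}|_R$ are still copies of $g$, which gives (2) and (3). The chain recurrent set consists of $\Lambda_\pm$ and finitely many hyperbolic fixed points. It does not change under composition with $\psi$, because $B$ lies in $\operatorname{int}A\setminus f_1(A)$ and $A$ is attracting. Hyperbolicity of the chain recurrent set implies Axiom A and the absence of cycles \cite{Shub}. This gives (1).

\textbf{Transversality outside the box.}
Let $Z$ be the union of $f_1(A)$, $R$, the sets $f_1^{-k}(B)$ for $0\le k<m$, and small closed neighborhoods of the remaining fixed points. Consider the Baire space of maps $\theta f_1$, where $\theta\in\Diff^\infty(M)$ is $C^1$-close to the identity and equals the identity on $Z$. These maps still satisfy (1)--(3). Property (4) is clear at fixed points and on orbits contained in $A$ or in $R$. Every other orbit that avoids $B$ meets $M\setminus Z$.

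We now argue as in the Kupka--Smale theorem. Fix a compact set $E\subset M\setminus Z$ and a number $k$. Consider only periodic points of period at most $k$, and only the compact parts of invariant manifolds and laminations obtained from the local ones by $k$ iterations. For these parts, (4) at the points of $E$ is an open condition.

It is also dense. Indeed, points of $E$ are wandering. Composing the map with a diffeomorphism supported in a small wandering ball moves the unstable manifolds in this ball by that diffeomorphism, and leaves the stable ones in place. Since the horseshoes are affine, the leaves in question are locally leaves of two smooth codimension-one foliations. Coincidence of the 2-jets of their leaves is a condition of codimension $n+n(n+1)/2>d$. So Thom's transversality theorem \cite[Ch.~3]{Hi}, applied in finitely many balls covering $E$, gives density. By the Baire theorem, some map $f_0$ of our space satisfies (4).
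\end{proof}

\textbf{Functions associated with a marking.}
Let $\kappa(x)$ be a smooth function of $|x|$ that equals $1$ for $|x|\le1$, equals $0$ for $|x|\ge2$, and has negative radial derivative in between. We use it in every dimension. Put
$$\rho_t=\frac1{10(t+1)^2},\qquad r_t=3\rho_t,\qquad v_{t,j}=(10(j-1)r_t,0,\dots,0)\in\bbR^{n-2}.$$
For a marking $P$, define functions on $J^n$ by
$$\varphi_t(u,v)=\sum_{j=1}^{m_t}\kappa\Big(\frac u2\Big)\,\kappa\Big(\frac{v-v_{t,j}}{r_t}\Big)\Bigg(1-\sum_{p\in P_{t,j}}\kappa\Big(\frac{(u-p,\,v-v_{t,j})}{\rho_t}\Big)\Bigg).$$
For $n=2$ the variable $v$ is absent. The terms with different $j$ have disjoint supports, and the only critical values of $\varphi_t$ are $0$ and $1$. The set $\{\varphi_t=1\}$ has $m_t$ components $\Pi_{t,j}$. The component $\Pi_{t,j}$ is the $n$-cell $\{|u|\le2,\ |v-v_{t,j}|\le r_t\}$ with $t$ round holes of radius $2\rho_t$, centered at the points $(p,v_{t,j})$, $p\in P_{t,j}$.

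Choose disjoint closed intervals $T_t\subset(0,1)$ around the points $z_t$, $t\ge1$. Choose smooth functions $\chi_t$ with values in $[0,1]$, supported in $T_t$ and equal to $1$ exactly at $z_t$. Let
$$\chi=\sum_t\chi_t,\qquad\varphi_P(w,z)=\sum_t\chi_t(z)\varphi_t(w).$$

For each $t$ there are finitely many possible functions $\varphi_t$. Hence there is a smooth function $e\ge0$ on $[-1,1]$, vanishing exactly at $-1,0,1$, such that $|e'|\le1/4$ and $\|e\chi_t\varphi_t\|_{C^t}\le2^{-t-2}$ for all $t$ and all markings. To get it, sum a locally finite partition of unity on $(-1,0)\cup(0,1)$ with small enough positive coefficients. Then $e(z)\varphi_P(w,z)$ is $C^\infty$ and depends continuously on $P$.

Consider all numbers
\begin{equation}\label{eq-bad}
\frac{z-z'}{e(z)}\quad(z\ne0),\qquad\quad\frac{z-z'}{e(z)(1-\chi(z))}\quad(z\ne z_0,z_1,z_2,\dots),
\end{equation}
where $z,z'\in C$. They form two locally Lipschitz images of subsets of $C\times C$, and so a set of measure zero. Fix $\lambda\in(0,1)$ outside this set.

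\textbf{The diffeomorphisms.}
Apply Lemma \ref{lem-model} with $\eta(z)=z-\lambda e(z)$. Define diffeomorphisms of $B$ by
$$\Psi_0(w,z)=(w,\eta(z)),\qquad\Psi_P(w,z)=\big(w,\ z-\lambda e(z)(1-\varphi_P(w,z))\big).$$
They agree near $\partial B$, and both are the identity on the slice $z=0$. Extend $\psi_P=\Psi_P\Psi_0^{-1}$ to $M$ by the identity, and put
$$f_P=\psi_P\circ f_0.$$
For $f_P$, the stable leaves of $\Lambda_+$ in $B$ are the slices $J^n\times\{z\}$, $z\in C$. The unstable leaves of $\Lambda_-$ in $B$ are their images under $\Psi_P$.

\begin{lemma}\label{lem-tang}
The set of tangencies between these leaves in $B$ is the union of the slice $z=0$ and the sets $\Pi_{t,j}\times\{z_t\}$. Moreover, $f_P\in\cA^\infty(M)$.
\end{lemma}

\begin{proof}
The listed points are clearly tangencies. Let $\Psi_P(w,z)=(w,z')$ be a tangency, where $z,z'\in C$ and $z\ne0$. Then $w$ is a critical point of $\varphi_P(\cdot,z)$, so $\varphi_P(w,z)$ equals $0$ or $\chi(z)$. We also have $z-z'=\lambda e(z)(1-\varphi_P(w,z))$. Since $\lambda$ is not of the form \eqref{eq-bad}, this forces $z=z'=z_t$ and $\varphi_t(w)=1$ for some $t$.

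By Lemma \ref{lem-model}(3), invariant manifolds of periodic points are therefore transverse in $B$. Orbits that avoid $B$, and the germs of invariant manifolds along them, are the same for $f_P$ and $f_0$. Thus (4) holds for $f_P$, and $f_P$ is Kupka--Smale. The rest is Lemma \ref{lem-model}(1).
\end{proof}

\section{Conjugate diffeomorphisms have equivalent limit measures}\label{sec-a}

\begin{proof}[Proof of Theorem \ref{th-family}(a)]
For $f=f_P$, let $\Sigma=W^u(\Lambda_-)\cap W^s(\Lambda_+)$. This is the set of wandering points whose $\alpha$- and $\omega$-limit sets consist of non-isolated points of the nonwandering set. Hence a conjugacy between two maps of our family respects $\Sigma$.

A \emph{plate with $t$ holes} is a connected component of $\Sigma$ that is homeomorphic to a compact $n$-manifold with $t+1$ boundary components. A \emph{sample} of this plate is the empirical measure of $t+1$ points, one in each boundary component. Let $\cM(f,S)$ be the set of non-Dirac measures on $M$ that are limits of samples of plates with $t$ holes, as $t\to\infty$ in $S$. These definitions are topological, so a conjugacy $h$ from $f_P$ to $f_{P'}$ satisfies
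$$h_*\cM(f_P,S)=\cM(f_{P'},S).$$

Let us find all plates. Since $C$ is totally disconnected, a connected subset of $\Sigma\cap B$ lies in one slice and in the $\Psi_P$-image of one slice. Therefore $\Pi_{t,j}\times\{z_t\}$ is a component of the compact set $\Sigma\cap B$. It lies in the interior of $B$, so it is a component of $\Sigma$. Thus it is a plate with $t$ holes, and so are its iterates.

Conversely, a small open $n$-ball in a plate lies in one local stable leaf and in one local unstable leaf. By invariance of domain it is open in both, so the two leaves coincide there. By Lemma \ref{lem-model}(4) and Lemma \ref{lem-tang}, the plate is an iterate either of some $\Pi_{t,j}\times\{z_t\}$ or of the component that contains the slice $z=0$. The second case gives at most one value of $t$ and does not affect $\cM(f_P,S)$.

Now consider a convergent sequence of samples of plates $f_P^k(\Pi_{t,j}\times\{z_t\})$ with $t\to\infty$. Both $\Pi_{t,j}\times\{z_t\}$ and its preimage under $\psi_P$ lie in slices. So if $k$ is unbounded, the limit is a Dirac measure by Lemma \ref{lem-model}(2). Otherwise we may assume that $k$ is constant. The distance between any sample of $\Pi_{t,j}\times\{z_t\}$ and the empirical measure of $P_{t,j}\subset\Delta$ tends to zero, since $\rho_t$, $z_t$ and $\max_j|v_{t,j}|$ tend to zero. Also, $f_P^k=f_0^k$ on $\Delta$. For regular $P$ we conclude that
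$$\cM(f_P,S)=\bigcup_{k\in\bbZ}(f_0^k)_*\cL(P,S).$$

Thus for every $\alpha\in\cL(P,\bbN)$, the measure $h_*\alpha$ is supported in one of the disjoint sets $f_0^k(\Delta)$. The supports of any two such $\alpha$ intersect, so $k$ does not depend on $\alpha$. Replacing $h$ by $f_{P'}^{-k}h$, we get $k=0$. Then $h_*\cL(P,S)\subset\cL(P',S)$ for all $S$. The same argument applies to $h^{-1}$, and its constant is also $0$ because it takes $h_*\alpha$ to $\alpha$. This gives the opposite inclusions.
\end{proof}

\section{Diffeomorphisms with asymptotic markings are conjugate}\label{sec-b}

We need a standard lemma on moving finite sets, cf.\ \cite{NS}.

\begin{lemma}\label{lem-move}
Let $U\subset\bbR^k$ be open and convex, $k\ge2$. Let $(p_i)$ and $(p'_i)$ be two finite lists of distinct points of $U$ with $|p_i-p'_i|<\eps$. Then there is a homeomorphism $G$, compactly supported in $U$, such that $\|G-\id\|<\eps$ and $G(x)=x+p'_i-p_i$ near each $p_i$.
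\end{lemma}

\begin{proof}
Choose $p''_i$ so close to $p_i$ that $\max|p''_i-p_i|+\max|p'_i-p''_i|<\eps$ and the simultaneous uniform motion from $(p_i)$ to $(p''_i)$ has no collisions. We may assume that $p''_i-p''_j$ is not parallel to $p'_i-p'_j$ for $i\ne j$. Then the uniform motion from $(p''_i)$ to $(p'_i)$ has no collisions either. Let $p_i(\tau)$ be the combined motion. For small $a>0$, the flow of the time-dependent vector field $\sum_i\kappa\big((x-p_i(\tau))/a\big)\dot p_i(\tau)$ gives $G$.
\end{proof}

We will also use two elementary observations.

\emph{Enlarging the balls.} Let $G$ be a homeomorphism that is the translation to $p'_i$ near each $p_i$. Suppose that the balls of radius $2a$ about the $p_i$ are disjoint, and likewise for the $p'_i$. Let $E,E'$ be radial homeomorphisms supported in these two systems of balls, which are homotheties with the same very small ratio on the balls of radius $a$. Then $(E')^{-1}GE$ is a translation on the whole ball of radius $a$ about each $p_i$. The maps $E,E'$ move points by at most $2a$.

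\emph{Short paths.} Let $G_0,G_1$ be homeomorphisms of a cube that fix its boundary. The Alexander trick, applied to $G_1G_0^{-1}$, joins them by a path $G_\tau$ of such homeomorphisms with $\|G_\tau-G_0\|\le\|G_1-G_0\|$. We call it a short path.

\begin{lemma}\label{lem-box}
If $P,P'$ are asymptotic, then there is a homeomorphism $\Phi$ of $B$ that fixes $\partial B$ pointwise, preserves every slice, and satisfies $\varphi_{P'}\circ\Phi=\varphi_P$.
\end{lemma}

\begin{proof}
Let $H$, $\pi_t$, $b_{t,j}$ be as in the definition of asymptotic markings.

\textbf{One plate.}
The map $H$ preserves orientation. By the Schoenflies theorem, it can be changed in arbitrarily small neighborhoods of the points $p\in P_{t,j}$ so that near $p$ it becomes the translation taking $p$ to $H(p)$. Compose the result with the map of Lemma \ref{lem-move} that takes each $H(p)$ to $b_{t,j}(p)$, and enlarge the balls with $a=2\rho_t$. We obtain $H_{t,j}\in\cH$ that translates the disc of radius $2\rho_t$ about each $p\in P_{t,j}$ to the disc about $b_{t,j}(p)$. Since $H$ is uniformly continuous, $\max_j\|H_{t,j}-H\|\to0$.

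\textbf{One slice.}
Define a homeomorphism of $J^n$ by $\widehat H(u,v)=(H_v(u),v)$. Here $H_v=H$ for $|v|\le2$, $H_v=\id$ for $|v|\ge3$, and $H_v$ runs along a path in $\cH$ in between. Define $H^t_v\in\cH$ to be $H_{t,j}$ for $|v-v_{t,j}|\le2r_t$, and $H_v$ outside the balls $|v-v_{t,j}|<3r_t$. In the remaining shells, interpolate by short paths.

Next choose a homeomorphism $\sigma_t$ of $\bbR^{n-2}$, supported in the ball of radius $20tr_t$ about the origin, that translates the ball of radius $2r_t$ about $v_{t,j}$ to the ball about $v_{t,\pi_t(j)}$ for each $j$. If $m_t=1$, take the identity. If $m_t=t$, then $n-2\ge2$, so we can apply Lemma \ref{lem-move} and enlarge the balls. This is the only place where we use $d\ge5$. Note that $20tr_t\le3/2$ and $20tr_t\to0$.

Put $\widehat H_t(u,v)=(H^t_v(u),\sigma_t(v))$. This homeomorphism fixes $\partial J^n$, and $\widehat H_t\to\widehat H$ uniformly. Let $\varphi'_t$ be the functions associated with $P'$. Elements of $\cH$ preserve the function $\kappa(u/2)$, so $\varphi'_t\circ\widehat H_t=\varphi_t$.

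\textbf{The box.}
Put $\Phi(w,z)=(\Phi_z(w),z)$, where $\Phi_z=\widehat H_t$ for $z\in T_t$, $\Phi_0=\widehat H$, and $\Phi_{\pm1}=\id$. On the complementary intervals use short paths. Since $\widehat H_t\to\widehat H$, the map $\Phi$ is continuous at $z=0$ as well. Outside the intervals $T_t$, both $\varphi_P$ and $\varphi_{P'}$ vanish. So $\Phi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-family}(b)]
Put
$$\Phi_+=\Psi_{P'}\Phi\Psi_P^{-1},\qquad\Phi_-=\Psi_0\Phi\Psi_0^{-1}.$$
By Lemma \ref{lem-box}, the maps $\Psi_{P'}\Phi$ and $\Psi_P$ have the same last coordinate. Hence $\Phi_+$ preserves every slice, and clearly so does $\Phi_-$. Both maps fix $\partial B$, and
\begin{equation}\label{eq-conj}
\Phi_+\psi_P=\psi_{P'}\Phi_-.
\end{equation}
Define $h$ on $f_0^k(B)$ as $f_0^k\Phi_+f_0^{-k}$ for $k\ge0$, and as $f_0^k\Phi_-f_0^{-k}$ for $k<0$. Let $h$ be the identity elsewhere. By Lemma \ref{lem-model}(2), the displacement of $h$ on $f_0^k(B)$ tends to zero as $|k|\to\infty$. So the bijection $h$ is a uniform limit of homeomorphisms, and hence a homeomorphism.

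On $f_0^{-1}(B)$, the equality $hf_P=f_{P'}h$ is \eqref{eq-conj}. Elsewhere $f_P=f_{P'}=f_0$, and the equality holds by the definition of $h$.
\end{proof}

\section{Dimensions three and higher}\label{sec-three}

We first describe a construction used in both main theorems. Let $X$ be $I$ or $Q$, with a metric bounded by $1$. Let $\Leb$ be the product Lebesgue measure on $X\times I$. For each $t$, fix points $a_{t,1},\dots,a_{t,t}\in X\times I$ whose empirical measures converge to $\Leb$.

For a nonempty closed set $K\subset X$, define two embeddings
$$\iota_K^\pm\colon X\times I\to X\times[-2,2],\qquad\iota_K^\pm(x,s)=\big(x,\pm(s+\dist(x,K))\big).$$
Let $Y_K^\pm$ be their images and $Y_K=Y_K^+\cup Y_K^-$. Then $Y_K^+\cap Y_K^-=K\times\{0\}$. Put $y_{t,j}(K)=\iota_K^+(a_{t,j})$ for even $t$, and $y_{t,j}(K)=\iota_K^-(a_{t,j})$ for odd $t$.

\begin{lemma}\label{lem-double}
Let $g$ be a homeomorphism of $X$ with $g(K)=K'$. Then there are a homeomorphism $h\colon Y_K\to Y_{K'}$ and permutations $\pi_t$ such that
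$$\max_j\dist\big(h(y_{t,j}(K)),\,y_{t,\pi_t(j)}(K')\big)\to0.$$
If $X=I$, $g$ is increasing, and $0,1\in K$, then $h$ extends to a homeomorphism of $J^2$ that fixes its boundary.
\end{lemma}

\begin{proof}
We use the following theorem. A nonatomic probability measure of full support on $I^2$ that vanishes on the boundary is taken to $\Leb$ by a homeomorphism fixing the boundary \cite{OU}. The same holds for the Hilbert cube, with the boundary replaced by a face \cite{OP}.

Apply it to $(g\times\id)_*\Leb$. We get a homeomorphism $\theta$ of $X\times I$ such that $\hat g=\theta\circ(g\times\id)$ preserves $\Leb$. It fixes $X\times\{0\}$, and it fixes the whole boundary if $X=I$. The two maps $\iota_{K'}^\pm\,\hat g\,(\iota_K^\pm)^{-1}\colon Y_K^\pm\to Y_{K'}^\pm$ agree on $K\times\{0\}$ and take it onto $K'\times\{0\}$. Together they define $h$.

The empirical measures of $(\hat g(a_{t,j}))_j$ and of $(a_{t,j})_j$ both converge to $\Leb$. By Lemma \ref{lem-match}(ii), there are permutations with $\max_j\dist(\hat g(a_{t,j}),a_{t,\pi_t(j)})\to0$. This proves the first statement.

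Let $X=I$. The copies of $\theta$ on the discs $Y_{K'}^\pm$ extend by the identity, so it suffices to extend the map induced by $g\times\id$. On $I\times[-3,3]$ use $(x,s)\mapsto(g(x),\ell_x(s))$. Here $\ell_x$ is the odd piecewise linear map that takes $\dist(x,K)$, $\dist(x,K)+1$, $3$ to $\dist(g(x),K')$, $\dist(g(x),K')+1$, $3$. For $3\le|s|\le4$, keep $s$ and interpolate linearly between $g$ and the identity. Outside $I\times[-4,4]$ use the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-three}]
We use Theorem \ref{th-family} with $m_t=1$.

\textbf{Linear orders.}
Let $L$ be a linear order on $\bbN$. For $l\in\bbN$, take the open interval of length $2^{-l}$ with left endpoint $\sum_{k<_Ll}2^{-k}$. These intervals are disjoint, are ordered like $L$, and have total length $1$. Let $F_L$ be their complement in $I$, and put
$$K_L=\tfrac16\big([0,1]\cup(1+F_L)\cup[2,3]\cup\{4\}\cup[5,6]\big)\subset I.$$
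Identify $J^2$ affinely with $\Delta$. Let $P(L)_{t,1}$ be the rounding of the list $y_{t,1}(K_L),\dots,y_{t,t}(K_L)$. The map $L\mapsto P(L)$ is Borel. The empirical measures converge to $(\iota^+_{K_L})_*\Leb$ along even $t$, and to $(\iota^-_{K_L})_*\Leb$ along odd $t$. These two measures have supports $Y^\pm_{K_L}$, so the marking is regular.

Suppose that $L\cong L'$. Map corresponding intervals to each other affinely. Since their unions are dense, this extends to an increasing homeomorphism of $I$ taking $F_L$ to $F_{L'}$. Hence an increasing homeomorphism takes $K_L$ to $K_{L'}$. By Lemma \ref{lem-double} the markings are asymptotic, and $f_{P(L)}\sim f_{P(L')}$.

Conversely, suppose that $f_{P(L)}\sim f_{P(L')}$. By Theorem \ref{th-family}(a), one homeomorphism takes $Y^+_{K_L}$ to $Y^+_{K_{L'}}$ and $Y^-_{K_L}$ to $Y^-_{K_{L'}}$. It therefore identifies the boundary circles of the two upper discs and takes $K_L\times\{0\}$ to $K_{L'}\times\{0\}$. The set $K_L\times\{0\}$ has exactly three components that are not points. The three open arcs of the circle between them contain infinitely many points, one point, and no points of this set, respectively. So each of these arcs and components goes to its counterpart, and the first arc keeps its direction. The gaps of $K_L$ in this arc are ordered like $L$. Thus $L\cong L'$.

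By (F2), graph isomorphism is Borel reducible to $\sim$, and $\sim$ is not Borel.

\textbf{No opposite reduction.}
For $x\in I$, let $\beta_x=\frac12(\delta_{(0,0)}+\delta_{(x,1)})$. Consider sequences $(x_t)$ in $I$ whose odd terms form a fixed dense sequence and whose even terms are arbitrary. Let $P_{t,1}$ be the rounding of $\lfloor t/2\rfloor$ copies of $(0,0)$ and $\lceil t/2\rceil$ copies of $(x_t,1)$. These markings are regular. If $x_t-x'_t\to0$, the corresponding markings $P,P'$ are asymptotic with $H=\id$, so $f_P\sim f_{P'}$.

Conversely, let $f_P\sim f_{P'}$, and take $h$ from Theorem \ref{th-family}(a). Using sets $S$ of odd numbers, we get $h_*\beta_x=\beta_x$ for every $x\in I$. So if $x_t\to x$ along any infinite set $S$, then $\cL(P',S)=\{\beta_x\}$, that is, $x'_t\to x$ along $S$. By compactness, $x_t-x'_t\to0$. Thus the relation of (F3) is Borel reducible to $\sim$, and $\sim$ is not classifiable by countable structures.
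\end{proof}

\section{Dimensions five and higher}\label{sec-five}

In the previous section, a point of $Y_K$ was represented by a hole. Now it will be represented by the distribution of the holes in a whole plate. For this we embed $Q$ in the space of measures on $\Delta$.

Fix a map $c\colon\bbN\to\bbN$ that takes every value infinitely often. For $y\in Q$, let $\omega_y$ be the law of $\sum_i\xi_i2^{-i}$, where the digits $\xi_i\in\{0,1\}$ are independent and $\xi_i=1$ with probability $(1+y_{c(i)})/3$. Put
$$\mu_y=\omega_y\times\Leb.$$
The mass of a dyadic rectangle is continuous in $y$, and these masses determine $y$. So $y\mapsto\mu_y$ is an embedding. A dyadic interval of generation $N$ has $\omega_y$-mass between $3^{-N}$ and $(2/3)^N$. Hence balls of a given radius have $\mu_y$-mass bounded below uniformly in $y$, and thin horizontal or vertical strips have uniformly small mass.

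The parameter $y$ can be estimated from finitely many digits. Namely, Chebyshev's inequality for the frequencies of digits gives the following.
\begin{itemize}
\item[$(*)$] For every nonempty closed $Y\subset Q$, every $\gamma>0$ and all large $N$, one can assign a point $\hat y(T)\in Y$ to each dyadic interval $T$ of generation $N$ so that, for every $y\in Y$, the intervals with $\dist(\hat y(T),y)>\gamma$ have total $\omega_y$-mass less than $\gamma$.
\end{itemize}
To get an estimate in $Y$, replace an estimate in $Q$ by a nearest point of $Y$.

\begin{proposition}\label{prop-OU}
For every homeomorphism $h\colon Y\to Y'$ between nonempty closed subsets of $Q$, there is $H\in\cH$ such that $H_*\mu_y=\mu_{h(y)}$ for all $y\in Y$.
\end{proposition}

We first prove an approximate version. A \emph{family} is a continuous map $y\mapsto\nu_y$ from $Y$ to the probability measures on $\Delta$. The distance between families is $\dd(\nu,\nu')=\sup_y\dd(\nu_y,\nu'_y)$.

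\begin{lemma}\label{lem-approx}
For every $\eps>0$ there is $\delta>0$ such that every family $\nu$ with $\dd(\mu,\nu)<\delta$ lies in the closure of $\{G_*\mu: G\in\cH,\ \|G-\id\|<\eps\}$. Moreover, every family lies in the closure of $\{G_*\mu:G\in\cH\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem-match}(i), we can choose $\delta$ so that for every $y$, the measures $\mu_y$ and $\nu_y$ have a coupling supported on pairs at distance at most $\eps/4$. If $\eps/4>\diam\Delta$, such a coupling exists for any $\nu$; this case gives the second statement. Fix an error $\gamma>0$.

Divide $\Delta$ into equal dyadic squares $D_i$ of diameter less than $\eps/4$. The couplings give decompositions $\nu_y=\sum_i\mu_y(D_i)\nu^0_{y,i}$, where $\nu^0_{y,i}$ is a probability measure on the closed $\eps/4$-neighborhood of $D_i$. To make them continuous in $y$, take a fine finite partition of unity $(q_l)$ on $Y$, choose $y_l\in\operatorname{supp}q_l$, and put $\nu_{y,i}=\sum_lq_l(y)\nu^0_{y_l,i}$. Since $\nu_y$ and $\mu_y(D_i)$ are continuous in $y$, for a fine enough partition we have
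\begin{equation}\label{eq-dec}
\dd\Big(\sum_i\mu_y(D_i)\nu_{y,i},\ \nu_y\Big)<\gamma\qquad\text{for all }y\in Y.
\end{equation}
By $(*)$ and uniform continuity, we can choose $N$, larger than the generation of the $D_i$, and points $\hat y(T)$ with the following property. For each $y\in Y$, we have $\dd(\nu_{\hat y(T),i},\nu_{y,i})<\gamma$ for all $i$ and all $T$ outside a set of $\omega_y$-mass less than $\gamma$.

Cut each rectangle $D_i\cap(T\times I)$ by horizontal lines into $k$ equal pieces. For every $y$, these $k$ pieces have equal $\mu_y$-mass. If $k$ is large, we can assign to them $k$ target points whose empirical measure is $\gamma$-close to $\nu_{\hat y(T),i}$. We take all targets distinct, interior to $\Delta$, and at distance less than $\eps/2$ from the corresponding $D_i$. Let $\tau$ be the map that sends every piece to its target. By \eqref{eq-dec} and the choice of $\hat y(T)$,
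$$\dd(\tau_*\mu,\nu)\le3\gamma+\gamma\diam\Delta.$$

By Lemma \ref{lem-move}, some $G_1\in\cH$ with $\|G_1-\id\|<3\eps/4$ takes the center of every piece to its target. In each piece choose a slightly smaller concentric rectangle, so that their union has $\mu_y$-mass greater than $1-\gamma$ for all $y$. Let $G_2\in\cH$ fix the boundaries of the pieces and squeeze each smaller rectangle into a tiny neighborhood of its center. If these neighborhoods are small enough, then $G=G_1G_2$ is $\gamma$-close to $\tau$ on the smaller rectangles. Thus $\dd(G_*\mu,\tau_*\mu)\le\gamma+\gamma\diam\Delta$ and $\|G-\id\|<\eps$. Since $\gamma$ was arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-OU}]
Define families on $Y$ by $\mu^k_y=\mu_y$ for even $k$, and $\mu^k_y=\mu_{h(y)}$ for odd $k$. Lemma \ref{lem-approx} applies to both, since the second one is a reparametrization of the family $\mu$ on $Y'$.

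Fix a complete compatible metric $D$ on $\cH$. For $F\in\cH$ and $k\ge1$, choose $\eps>0$ such that $\|G-\id\|<\eps$ implies $D(FG,F)<2^{-k}$. Let $\delta(F,k)\le1/k$ be a number given by Lemma \ref{lem-approx} for this $\eps$ and for both families.

We construct $F_0=\id,F_1,F_2,\ldots\in\cH$ such that
\begin{equation}\label{eq-ind}
\dd\big((F_{k-1}^{-1}F_k)_*\mu^k,\ \mu^{k-1}\big)<\delta(F_{k-1},k)\qquad\text{for all }k\ge1.
\end{equation}
The second statement of the lemma gives $F_1$. Suppose that \eqref{eq-ind} holds for $k$. By the first statement, there are maps $G$ with $D(F_{k-1}G,F_{k-1})<2^{-k}$ for which $G_*\mu^{k-1}$ is arbitrarily close to $(F_{k-1}^{-1}F_k)_*\mu^k$. Put $F_{k+1}=F_{k-1}G$. Then
$$(F_k^{-1}F_{k+1})_*\mu^{k+1}=(F_k^{-1}F_{k-1})_*G_*\mu^{k-1}$$
is arbitrarily close to $\mu^k$, so we can achieve \eqref{eq-ind} for $k+1$.

Since $D(F_{k+1},F_{k-1})<2^{-k}$, the even and the odd subsequences converge to some $F_{\rm even},F_{\rm odd}\in\cH$. Passing to the limit in \eqref{eq-ind} along even $k$, we see that $H=F_{\rm odd}^{-1}F_{\rm even}$ is the required map.
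\end{proof}

\begin{proof}[Proof of Theorem \ref{th-complete}]
By (F1), it suffices to reduce homeomorphism of nonempty compact sets $K\subset Q$ to $\sim$ on $\cA^\infty(M)$. Replacing $K$ by $\{0\}\times K$, we may assume that all these sets lie in one face of $Q$. They are then $Z$-sets, so every homeomorphism between two of them extends to a homeomorphism of $Q$, by Anderson's theorem \cite{And}.

We use Theorem \ref{th-family} with $m_t=t$, and the construction of Sec.~\ref{sec-three} with $X=Q$. Identify $Q\times[-2,2]$ with $Q$, so that $Y_K\subset Q$. For $y\in Q$, let $P_t(y)$ be the $t$-element subset of $\Gamma_t$ whose empirical measure is closest to $\mu_y$, with ties broken in a fixed order. These empirical measures converge to $\mu_y$ uniformly in $y$. Define
$$P(K)_{t,j}=P_t\big(y_{t,j}(K)\big),\qquad1\le j\le t.$$
The map $K\mapsto P(K)$ is Borel. The points $a_{t,1},\dots,a_{t,t}$ become dense in $Q\times I$ as $t\to\infty$, so
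$$\cL(P(K),2\bbN)=\{\mu_y:y\in Y_K^+\},\qquad\cL(P(K),2\bbN-1)=\{\mu_y:y\in Y_K^-\}.$$
All these measures have support $\Delta$, so the marking is regular.

The intersection of the two displayed sets is homeomorphic to $K$. If $f_{P(K)}\sim f_{P(K')}$, then the map $h_*$ from Theorem \ref{th-family}(a) is a homeomorphism between these intersections for $K$ and $K'$. Thus $K$ and $K'$ are homeomorphic.

Conversely, let $K$ and $K'$ be homeomorphic. Extend the homeomorphism to $Q$, and take $h\colon Y_K\to Y_{K'}$ and $\pi_t$ from Lemma \ref{lem-double}. By Proposition \ref{prop-OU}, there is $H\in\cH$ with $H_*\mu_y=\mu_{h(y)}$ for all $y\in Y_K$. Consider the two $t$-element sets
$$H\big(P(K)_{t,j}\big)\qquad\text{and}\qquad P(K')_{t,\pi_t(j)}.$$
The distances from their empirical measures to $\mu_{h(y_{t,j}(K))}$ tend to zero, uniformly in $j$. The $\mu_y$-masses of balls of a given radius are bounded below uniformly in $y$. So Lemma \ref{lem-match}(ii) gives bijections between these two sets whose displacement tends to zero, uniformly in $j$. Hence $P(K)$ and $P(K')$ are asymptotic, and $f_{P(K)}\sim f_{P(K')}$ by Theorem \ref{th-family}(b).
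\end{proof}

\begin{thebibliography}{DDSWY26}

\bibitem[And67]{And} R.~D.~Anderson, \emph{On topological infinite deficiency}, Michigan Math. J. \textbf{14} (1967), 365--383.

\bibitem[BCF+23]{open} J.~Buzzi, N.~Chandgotia, M.~Foreman, S.~Gao, F.~Garc\'ia-Ramos, A.~Gorodetski, F.~Le Ma\^itre, F.~Rodr\'iguez-Hertz, and M.~Sabok, \emph{Open questions in descriptive set theory and dynamical systems}, arXiv:2305.00248.

\bibitem[DDSWY26]{DDSWY} X.~Dai, W.~Deng, Y.~Shi, T.~Wu, and Y.~Yang, \emph{The Borel complexity of conjugacy for minimal compact systems}, arXiv:2612.11836.

\bibitem[FG22]{FG} M.~Foreman and A.~Gorodetski, \emph{Anti-classification results for smooth dynamical systems. Preliminary report}, arXiv:2206.09322.

\bibitem[FS89]{FS} H.~Friedman and L.~Stanley, \emph{A Borel reducibility theory for classes of countable structures}, J. Symbolic Logic \textbf{54} (1989), 894--914.

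\bibitem[Gon25]{Gon} N.~Goncharuk, \emph{Anti-classification for flows on two-tori}, arXiv:2503.18847.

\bibitem[Hir76]{Hi} M.~W.~Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem[Hjo00]{Hj} G.~Hjorth, \emph{Classification and orbit equivalence relations}, Amer. Math. Soc., 2000.

\bibitem[Kan08]{Kan} V.~Kanovei, \emph{Borel equivalence relations: structure and classification}, Amer. Math. Soc., 2008.

\bibitem[NS75]{NS} Z.~Nitecki and M.~Shub, \emph{Filtrations, decompositions, and explosions}, Amer. J. Math. \textbf{97} (1975), 1029--1047.

\bibitem[OP78]{OP} J.~C.~Oxtoby and V.~S.~Prasad, \emph{Homeomorphic measures in the Hilbert cube}, Pacific J. Math. \textbf{77} (1978), 483--497.

\bibitem[OU41]{OU} J.~C.~Oxtoby and S.~M.~Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. \textbf{42} (1941), 874--920.

\bibitem[Pal78]{Pal} J.~Palis, \emph{A differentiable invariant of topological conjugacies and moduli of stability}, Ast\'erisque \textbf{51} (1978), 335--346.

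\bibitem[Pen25]{Peng} B.~Peng, \emph{Anti-classification results for conjugacy of diffeomorphisms on manifolds}, arXiv:2505.09491.

\bibitem[Rob71]{Robb} J.~W.~Robbin, \emph{A structural stability theorem}, Ann. of Math. \textbf{94} (1971), 447--493.

\bibitem[Rob76]{Robi} C.~Robinson, \emph{Structural stability of $C^1$ diffeomorphisms}, J. Differential Equations \textbf{22} (1976), 28--73.

\bibitem[Shu87]{Shub} M.~Shub, \emph{Global stability of dynamical systems}, Springer, 1987.

\bibitem[Sma67]{Sm} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem[Str65]{Str} V.~Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. \textbf{36} (1965), 423--439.

\bibitem[Zie16]{Ziel} J.~Zielinski, \emph{The complexity of the homeomorphism relation between compact metric spaces}, Adv. Math. \textbf{291} (2016), 635--645.

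\end{thebibliography}
\end{document}
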